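\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\D{\mathbb D}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\cR{\mathcal R}\def\cP{\mathcal P}\def\eps{\varepsilon}

\begin{document}
\title{H\'enon maps with a continuum of attractors and no physical measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the real H\'enon family contains diffeomorphisms which have a trapping region and no physical measure. For these maps, Lebesgue almost every bounded forward orbit equidistributes on a Lyapunov stable odometer. There are uncountably many such odometers, and each attracts a set of zero area. In particular there is no minimal attractor in the sense of Milnor.

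The proof splits a H\'enon-like renormalization into two, by way of a Milnor swallow, and repeats this for every renormalization obtained. The two parameters of the family suffice: each splitting is carried out along curves on which a Schmidt game keeps all the other renormalizations away from sinks.
\end{abstract}
\maketitle

Berger \cite{Be18} established two kinds of renormalization in the H\'enon family. In a \emph{swallow}, an iterate of the map behaves like a composition of two quadratic maps. With \emph{twin babies}, two distinct H\'enon-like renormalizations share almost all bounded orbits.

Here the first kind is used to produce the second, and this is done at all scales, so that every baby has twins in its turn (Theorem \ref{thmC}). In the limit, the area is spread without atoms over a Cantor set of attractors (Theorem \ref{thmA}).

\section{Statement of Theorem \ref{thmA}}

\subsection{Physical measures in the H\'enon family}
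Consider the H\'enon map
\[h_{a\,b}(x,y)=(x^2+a-by,\;x).\]
An invariant probability measure is \emph{physical} if the empirical measures $\frac1n\sum_{k<n}\delta_{h^k(z)}$ converge to it for a set of points $z$ of positive area. Palis \cite{Pal00} conjectured that for typical systems, finitely many physical measures describe almost all orbits.

Many H\'enon maps are known to have physical measures. These may be sinks, infinitely many of which can coexist \cite{New74}. They may be SRB measures \cite{BC91,BY93}, or be carried by period-doubling Cantor sets \cite{CLM05}. Two non-periodic attractors can coexist \cite{BP18,Pa19}. Answering a question of Lyubich, Berger \cite{Be18} found maps with exactly two attractors. Berger and Biebler \cite{BB23} found H\'enon maps of higher degree with a wandering domain on which the empirical measures diverge. Their result concerns one open set of initial conditions, and does not exclude sinks elsewhere.

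In dimension one, Hofbauer and Keller \cite{HK90} found quadratic maps with no physical measure. For $b\neq0$ there is a new difficulty. The critical point is replaced by a Cantor set of folds, and each of them may create a sink.

\subsection{A continuum of attractors}
Let $a_2=-1.8929\ldots$ be the parameter for which the third iterate of $0$ under $Q(x)=x^2+a_2$ is $-\alpha$, where $\alpha<0$ is a fixed point of $Q$. Put $I=[-1.9,\,1.75]$.

\begin{theorem}[Main result]\label{thmA}
Every neighborhood of $(a_2,0)$ contains a parameter $(a,b)$ with $b<0$ such that $h=h_{a\,b}$ maps $I^2$ into itself and has pairwise disjoint invariant Cantor sets $K_\omega\subset I^2$, $\omega\in\{0,1\}^\N$, with the following properties.
\begin{enumerate}
\item Each $K_\omega$ is a decreasing intersection of compact, forward invariant neighborhoods, and $h|K_\omega$ is conjugate to an odometer.
\item Lebesgue almost every point of $\R^2$ with bounded forward orbit is attracted by some $K_\omega$. Its empirical measures converge to the unique invariant probability measure on $K_\omega$.
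\item For every $\omega$, the set of points attracted by $K_\omega$ has zero area.
\end{enumerate}
In particular $h$ has no physical measure.
\end{theorem}

Unlike the examples of Hofbauer and Keller, these maps have time averages almost everywhere. However, two points chosen at random almost surely have different statistics. This is familiar for conservative maps with KAM circles. It cannot happen for a smooth interval map with non-flat critical points, which has only finitely many non-periodic attractors \cite{BL91,SV04}.

Recall from \cite{Mil85} that a compact set is an \emph{attractor} if it attracts a set of positive area, and no proper compact subset attracts almost all of that set. It is \emph{minimal} if no proper compact subset attracts a set of positive area.

\begin{coro}
The maps of Theorem \ref{thmA} have no minimal attractor.
\end{coro}
\begin{proof}
The points attracted by a given attractor induce a measure on $\{0,1\}^\N$, which has no atoms by (3). So two disjoint cylinders have positive measure. By \S\ref{cantor}, the corresponding sets $K_\omega$ lie in two disjoint compact sets. Intersect the attractor with one of them.
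\end{proof}

\begin{rema}
The parameters are obtained by infinitely many adjustments. We do not claim that they have positive measure, so Palis' conjecture is not affected. Nor do we answer Question 3 of \cite{Open}, which asks for divergent time averages.
\end{rema}

\subsection{Strategy}
The attractors are the branches of an infinite tree of renormalizations. There are three difficulties.

First, all renormalizations depend on the same two parameters. While one is being adjusted, none of the others may fall into a window with a sink. We adjust by choosing curves in parameter space, and protect the other renormalizations by a game along these curves (\S\ref{game}).

Second, twins need two conditions, and this leaves no curve to play on. We overcome this by passing through a swallow whose parameter box is comparable in length to its distance from a point selected by the game (\S\ref{split}).

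Third, we must follow almost every orbit down the tree, and show that each splitting really divides the area (\S\ref{proofA}).

From \cite{Be18} we take the parameter $a_2$, the scalings of multi-renormalization, and the idea of using the two strips which cross the critical line, one being much thinner than the other. Swallows were discovered by Milnor \cite{Mil92}. Describing pieces by their boundary values goes back to Shilnikov and to Palis--Yoccoz \cite{Sh67,PY01}. The game is of Schmidt's type \cite{Sch66}. No theorem of these papers is used below.

\subsection{Conventions}
$D(z,r)$ is a complex disc and $\D=D(0,1)$. All holomorphic functions and families are real on the reals. We write $x\asymp y$ if $|x/y|$ is bounded above and below.

The number $\kappa>0$ is a small absolute constant, and the constants in $O(\kappa)$ are numerical. Other implied constants, and constants $C$, may depend on $\kappa$ and on the distance $\rho$ from $0$ of the tracks in use (\S\ref{tracks}). They never depend on $\delta$ or on the lengths of orbits.

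\section{Systems, pieces and renormalization}

\subsection{The quadratic map $Q$}
The critical orbit of $Q$ is
\[0\mapsto-1.8929\mapsto1.6902\mapsto0.9639\mapsto\alpha=-0.9639,\]
and $Q(I)\subset[-1.893,\,1.718]$. The points $\pm\alpha$ cut the \emph{core} $[a_2,Q(a_2)]$ into a Markov partition whose graph is connected and has cycles of lengths 2 and 3. The following facts are standard or elementary; see \cite{MS93}.
\begin{itemize}
\item[(Q1)] For $y\in I$, each component of $Q^{-m}(D(y,0.3))$ is mapped with degree at most $2$. If $|Q^m(x)|\le0.1$ then $|DQ^m(x)|\ge0.4$.
\item[(Q2)] If $J\subset I$ is an interval, then $Q^m(J)$ contains the core for all $m\ge C\log(8/|J|)$.
\item[(Q3)] For each $\rho>0$, $Q$ is uniformly expanding along the orbits in $I\setminus(-\rho,\rho)$.
\item[(Q4)] The sums of $1/DQ^k(a_2)$ over even $k\ge0$ and over odd $k$ are $S_e=0.950\ldots$ and $S_o=-0.319\ldots$
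\item[(Q5)] The preimages of $0$ are $\pm1.376$. Those of $+1.376$ are $\pm1.808$, and only $-1.808$ lies in $I$.
\end{itemize}
For (Q1), note that the disc contains at most one postcritical point, and that inverse branches map $D(0,0.9)$ into $D(0,2)$.

\subsection{Systems}
We regard a H\'enon map as a second order recurrence. The following class of recurrences is preserved by renormalization.

\begin{defi}
A \emph{system} of period $1$ or $2$ is a sequence $\cR=(U_k,B_k)_k$ of that period, where $B_k\in\C^*$ and
\[U_k(x,x')=x^2+A_k-x'+\eps_k(x,x'),\qquad\eps_k(0,0)=0,\]
is holomorphic on $D(0,20)^2$. Its \emph{orbits} are the solutions of
\begin{equation}\label{rec}
U_k(x_k,x_{k+1})+B_k\int_0^{x_{k-1}}\partial_2U_{k-1}(s,x_k)\,ds=0 .
\end{equation}
It is a \emph{$\delta$-system} if $|A_k-a_2|$, $|B_k|$ and the sup norms $\|\eps_k\|$ are at most $\delta$. A system of period 2 is a \emph{swallow}.
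\end{defi}

The map $h_{a\,b}$ is the system of period 1 with $A=a$, $B=b$, $\eps=0$. We omit the index $k$ when possible. For small $\delta$ and $|x_{k-1}|,|x_k|<3$, equation \eqref{rec} reads $x_{k+1}=\Phi(x_k,x_{k-1})$, with
\begin{equation}\label{Phi}
\Phi(x,y)=g(x)-By\,(1+O(\delta)),\qquad g=Q+O(\delta).
\end{equation}
Here $g$ is defined by $U(x,g(x))=0$. Its critical point is denoted by $c$. A real orbit which enters $I$ stays in $I$.

A real system of period 1 is \emph{$\rho$-quiet} if $|g^k(c)|\ge\rho$ for all $k\ge1$.

\begin{fact}\label{beta}
For a real $\delta$-system, the set of $(x_0,x_1)$ whose orbit stays in $[-2.1,2.1]\setminus I$ has zero area.
\end{fact}
\begin{proof}
Such an orbit has $x_k>1.75$ for $k\ge2$. Two of them with the same $x_0$, and with $x_1$ of the same sign, separate by a factor 3 at each step. So they coincide.
\end{proof}

\subsection{Tracks and pieces}\label{tracks}
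A \emph{$\rho$-track} is a sequence $y_1,\dots,y_L$ in $I$ with $|y_k|\ge\rho$ and $y_{k+1}=Q(y_k)+O(\delta)$ for $k<L$. Let $\delta$ be small in terms of $\rho$. By (Q3), the usual shadowing and distortion arguments give $r_1=r_1(\rho)>0$ with the following properties.

The inverse branches of the maps $g$ along the track are holomorphic maps $G_k:D(y_L,2r_1)\to D(y_k,\rho/2)$, with $G_L=\mathrm{id}$. The ratio $|G_k'/G_m'|$ is exponentially small in $m-k\ge0$. We have $G_1'=\sigma(1+O(\kappa))$, where $\sigma=G_1'(y_L)$ is the \emph{width} of the track. A pseudo-orbit of $g$ with errors at most $e$ which follows the track satisfies $x_1=G_1(x_L)+O(e)$. If $e\ll|\sigma|$, any such pseudo-orbit starting in $G_1(D(y_L,1.5r_1))$ does follow the track. The same holds for each truncation $y_1,\dots,y_k$, and the width drops by a factor at most $4$ from one truncation to the next.

When the system varies, $d\log\sigma=O(L\|dU\|)$ and $dG_1=-\sum_{k<L}dg(G_k)/Dg^k(G_1)$. Hence, if $y_1$ is close to $a_2$ and $L$ is large, (Q4) gives
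\begin{equation}\label{trans}
dA_0-dG_1=(S_e+o(1))\,dA_0+(S_o+o(1))\,dA_1+O(\|d\eps\|).
\end{equation}
In period 1 the main term is $0.63\,dA$.

\begin{fact}[Closing a track]\label{closing}
For each $\rho$ there is $\rho'>0$ such that every $\rho$-track can be turned into a $\rho'$-track ending at $0$, by moving $y_L$ by less than $r_1$, pulling back by the $G_k$, and appending boundedly many points. The new length modulo $4$ can be prescribed, and the last point before $0$ is negative.
\end{fact}
\begin{proof}
By (Q2), a bounded iterate of $(y_L-r_1,y_L+r_1)\cap I$ contains the first four preimages of $0$ under the negative branch. A preimage of $0$ does not meet $0$ earlier, since $0$ is not periodic. Only finitely many preimages are used.
\end{proof}

\begin{defi}
A \emph{piece} of length $L$ and width $\sigma$ is an orbit segment $x_0,\dots,x_L$ in $D(0,3)$ which depends holomorphically on $(x_0,x_L)\in D(0,2)\times D(0,r_1)$, solves \eqref{rec} for $0<k<L$, and satisfies $\partial_1x_1=O(B)$ and $\partial_2x_1=\sigma(1+O(\kappa))$.
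\end{defi}

\begin{lemm}\label{piece}
A track ending at $0$, of width $|\sigma|\gg|B|$, defines a piece. Moreover $x_1=G_1(x_L)+O(B)$ and $|\partial_1x_k|\le(C|B|)^k$.
\end{lemm}
\begin{proof}
By \eqref{Phi}, orbits are pseudo-orbits of $g$ with errors $O(B)$. So for $|x_0|<3$, the orbit with $x_1=G_1(w)$ ends at $x_L=w+O(B/\sigma)$. Invert this in $w$ and use Cauchy's estimates. The same argument for $y_{k+1},\dots,y_L$ gives $x_{k+1}$ as a function of $(x_k,x_L)$, with derivative $O(B)$ in $x_k$.
\end{proof}

\subsection{Renormalization}\label{renorm}
Consider one or two pieces $x^i$, indexed cyclically, with small widths $\sigma_i$. If the system is a swallow we take one piece, of even length. Put
\[V_i(x_0,x_L)=B_L\int_0^{x^i_{L-1}}\partial_2U_{L-1}(s,x_L)\,ds,\qquad W_i(x,x')=U_0\big(x,x_1^i(x,x')\big)+V_{i-1}(c_{i-1},x).\]
Since $\partial_1W_i=2x+O(\delta)$, there are unique small $c_i$ with $\partial_1W_i(c_i,c_{i+1})=0$. They satisfy
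\begin{equation}\label{ci}
|c_i-c|=O\big(|B|+|g(c)-x^i_1(c_i,c_{i+1})|\big).
\end{equation}
Write the values of $W_i$, $\frac12\partial_1^2W_i$ and $\partial_2W_i$ at $(c_i,c_{i+1})$ as $\mu_i$, $q_i$ and $-q_i\tilde\sigma_i$. Then $q_i=1+O(\delta)$ and $\tilde\sigma_i=\sigma_i(1+O(\kappa))$. Define $\gamma_i\ne0$ by $\gamma_i^2=\tilde\sigma_i\gamma_{i+1}$. Thus $\gamma=\tilde\sigma$ for one piece, and $\gamma_i^3=\tilde\sigma_i^2\tilde\sigma_{i+1}$ for two.

\begin{prop}\label{ren}
There is a system $\cR'$, the \emph{renormalization} along these pieces, with
\[A_i'=\frac{\mu_i}{q_i\gamma_i^2},\qquad\|\eps_i'\|=O(\max_j|\gamma_j|).\]
A sequence $(X_k)$ is an orbit of $\cR'$ if and only if the pieces with boundary values $c_k+\gamma_kX_k$ concatenate to an orbit of $\cR$. If $\mathbf B_i=B_1\cdots B_L$ is the product along the piece $x^i$, then $B_i'=\mathbf B_{i-1}\,q_{i-1}\gamma_{i-1}^3/(q_i\gamma_i^3)$.
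\end{prop}
\begin{proof}
Put $S_k(x,x')=\int_0^xU_k(s,x')\,ds$. Equation \eqref{rec} says that $\sum_{k<L}(B_1\cdots B_k)^{-1}S_k(x_k,x_{k+1})$ is stationary in $x_1,\dots,x_{L-1}$. So along a piece its differential is $U_0(x_0,x_1)\,dx_0+\mathbf B_i^{-1}V_i\,dx_L$. As this form is closed, $\partial_1V_i=\mathbf B_i\,\partial_2W_i$.

Let $x^-,x,x'$ be consecutive boundary values. Equation \eqref{rec} at the junction $x$ becomes
\[W_i(x,x')+\mathbf B_{i-1}\int_{c_{i-1}}^{x^-}\partial_2W_{i-1}(s,x)\,ds=0.\]
This is \eqref{rec} for $U_i'(X,X')=W_i(c_i+\gamma_iX,c_{i+1}+\gamma_{i+1}X')/(q_i\gamma_i^2)$. Since $W_i$ is bounded and $\partial_2W_i=O(\sigma_i)$, Taylor's formula and Cauchy's estimates bound $\eps_i'$.
\end{proof}

Put $\varphi_i(x)=\Phi\big(x,x^{i-1}_{L-1}(c_{i-1},x)\big)$. By the definition of $\Phi$,
\begin{equation}\label{J}
W_i(x,c_{i+1})=(1+O(\delta))\big(\varphi_i(x)-x_1^i(x,c_{i+1})\big),
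\end{equation}
with a holomorphic factor. Suppose that $|A_i'-a_2|\le\kappa$. Consider any orbit of $\cR$ with $|x_0|<r_1/2$ and
\begin{equation}\label{leaf}
|B|\cdot\big|x_{-1}-x^{i-1}_{L-1}(c_{i-1},x_0)\big|\le\kappa|\gamma_i|^2 .
\end{equation}
Then $x_1=\varphi_i(x_0)+O(\kappa)\gamma_i^2$. With $X=(x_0-c_i)/\gamma_i$, \eqref{J} gives the \emph{return formula}
\begin{equation}\label{return}
x_1-x_1^i(x_0,c_{i+1})=\gamma_i^2\big(Q(X)+O(\kappa)(1+|X|^2)\big).
\end{equation}
If moreover $|x_0-c_i|^2\le r_1|\sigma_i|/2$, the orbit follows the piece $x^i$. It ends at $c_{i+1}+\gamma_{i+1}X'$, where $X'=Q(X)+O(\kappa)(1+|X|^2)$.

\section{Keeping many systems quiet}\label{game}

A \emph{$\delta$-sequence} is a sequence of holomorphic functions $\xi_k(t)$ such that $\xi_{k+1}$ is defined, and equals $Q\circ\xi_k+O(\delta)$, wherever the previous terms have modulus less than 3. Let $J=[t-\ell,t+\ell]$. We say that $\xi_k$ has \emph{size} $\varsigma$ on $J$ if it is univalent on $D(t,2\ell)$, maps $J$ into $I$, and $\ell|\xi_k'(t)|=\varsigma$.

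\begin{lemm}\label{step}
There is an integer $\Lambda_0$ such that for every $\Lambda\ge\Lambda_0$ there are $s=s(\Lambda)>0$ and $C$ with the following property. Suppose that $\xi_k$ has size $\varsigma\le s$ on $J$ and that $\delta\le\varsigma^C$. Cut $J$ into $\Lambda$ equal intervals. Then, on all but at most $\Lambda_0-2$ of them, some $\xi_{k'}$ with $k<k'\le k+C\log(1/\varsigma)$ has size in $[s/10,s]$, and $|\xi_m|\ge\varsigma^C$ for $k\le m<k'$.
\end{lemm}
\begin{proof}
We may take $J=[-1,1]$; write $\xi=\xi_k$. Fix a small numerical $s_*>0$, and let $m$ be the first integer with $|Q^m\xi(J)|\ge s_*$. By (Q2), $m=O(\log(1/\varsigma))$. Let $W\ni\xi(0)$ be the component of the preimage of $D(Q^m\xi(0),0.3)$ under $Q^m$. By (Q1), $\xi(J)$ has small hyperbolic diameter in $W$. So by Koebe's theorem $W\supset\xi(D(0,1.5))$.

Thus $f=Q^m\circ\xi$ is bounded on $D(0,1.5)$, has at most one critical point $u_*$ there, and oscillates by at least $s_*$ on $J$. These functions form a compact family. By Hurwitz's theorem, $|f'(u)|\ge C^{-1}\min(1,|u-u_*|)$ on $J$, where the minimum is 1 if there is no $u_*$. Also $|f''|\le C$ near $J$.

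Hence, for all but boundedly many of the $\Lambda$ intervals, $f$ is univalent on the concentric disc of radius $3/\Lambda$ and has size at least $s:=(C\Lambda)^{-2}$. Fix such an interval. All $Q^j\xi$, $j\le m$, are univalent on this disc. For $j=0$ the size is less than $s/10$ if $\Lambda$ is large. The first $j$ for which it exceeds $s/8$ has size at most $s/2$. For $i<j$, the function $Q^i\xi$ omits $0$ on the disc and has size at least $4^{-m}s$. So by Koebe's theorem $|Q^i\xi|\ge4^{-m}s/C$ on the disc of radius $2.5/\Lambda$. On that disc $\xi_{k+i}=Q^i\xi+O(5^i\delta)$ for $i\le j$, which completes the proof.
\end{proof}

\begin{defi}
A holomorphic family $(\cR_t)_{t\in\D}$ of $\delta$-systems of period 1 is \emph{$(\rho,\theta)$-transverse} if there are $\ell\ne0$ and a $\rho$-quiet $\delta$-system $\cR_*$ such that
\[|dA/dt-\ell|\le|\ell|/100,\qquad\|d\eps/dt\|\le3\delta|\ell|,\qquad\|U_t-U_*\|\le|\ell|/\theta .\]
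\end{defi}

\begin{prop}\label{wait}
For $0\le j\le N$, let $(\cR^j_t)_t$ be a $(\rho_j,\theta_j)$-transverse family of $\delta_j$-systems. If $\delta_j\le\delta_j'$ for all $j$, there is $t\in[-\frac14,\frac14]$ such that each $\cR^j_t$ is $\rho_j'$-quiet. The positive numbers $\delta_j',\rho_j'$ depend only on $\rho_j$, $\theta_j$ and $N$. For the \emph{leader} $j=0$ they do not depend on $N$.

The leader may be replaced by a $\delta$-sequence such that $\xi_0$ has small size $\varsigma$ on $[-\frac14,\frac14]$ and $\delta\le\varsigma^C$. Then $t$ lies in an interval given by Lemma \ref{step} for $\Lambda_0$, with a time $k_1$, and $|\xi_k(t)|\ge\rho_0$ for all $k\ge k_1$. Here $\rho_0>0$ is absolute.
\end{prop}
\begin{proof}
Choose $q$ with $2^q>N\Lambda_0$, and put $\Lambda=\Lambda_0^q$. Let $s=s(\Lambda_0)$ for the leader and $s=s(\Lambda)$ for the others.

Fix one family, and consider $\xi_k(t)=g_t^k(c_t)$. Let $G_1$ and $\sigma_k$ correspond to the track $y_m=g_*^m(c_*)$, $m\le k$. Take $\varsigma_1$ small in terms of $s,\theta,\rho$, and let $k$ be the first integer with $|\ell/\sigma_k|\ge\varsigma_1$. As $\ell=O(\delta)$, $k$ is large. As $k|\ell|=o(1)$, the width for $g_t$ is $\sigma_k(1+o(1))$.

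The function $\mu(t)=g_t(c_t)-G_{1,t}(y_k)$ is $O(\ell/\theta)$. By \eqref{trans}, $\mu'$ is within 3\% of $0.63\,\ell$. Now $\xi_k$ is determined by $G_{1,t}(\xi_k)=G_{1,t}(y_k)+\mu$, so
\[\xi_k=y_k+(1+o(1))\mu/\sigma_k+O(\varsigma_1^2/\theta^2).\]
Hence $\xi_k$ has size in $[\varsigma_1/10,s]$ on $[-\frac14,\frac14]$, and the earlier terms avoid $(-\rho/2,\rho/2)$.

Cut the interval into $\Lambda$ parts. Applying Lemma \ref{step} $q$ times with $\Lambda_0$, we find $2^q$ parts which suit the leader. Applying it once with $\Lambda$, each other sequence excludes fewer than $\Lambda_0$ parts. So one part suits all of them. On it, all sizes lie in $[s/10,s]$, and we can repeat indefinitely with fixed constants. Let $t$ be the common point of the nested intervals.
\end{proof}

\section{Renormalization Theorems \ref{thmB} and \ref{thmC}}

\subsection{Configurations}
We fix a small $b_0<0$ and use the parameters $p=(a,\beta)$, where $b=b_0e^\beta$ and $\beta$ is small. Every system of period 1 below is an iterated renormalization of $h_{a\,b}$. By Proposition \ref{ren} it has $B=b^T$, where $T$ is its period under $h_{a\,b}$. We put $n=T\log(1/|b_0|)$, so that $\log(1/|B|)\asymp n$.

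\begin{defi}
A \emph{configuration of complexity $P$} consists of a real parameter $p$ and systems $\cR_1,\dots,\cR_N$ of period 1, holomorphic on the complex ball of radius $e^{-P}$ about $p$. Their periods $T_j$ are odd, and $n_j\le e^P$. There are numbers $\delta_j\ge e^{-P}$, $\rho_j>0$ and $\omega_j\ge1$ such that the following hold on the ball, with $\|u\|_j=|dA_j(u)|+\omega_j|d\beta(u)|$.
\begin{itemize}
\item[(C1)] $\cR_j$ is a $\delta_j$-system, and it is $\rho_j$-quiet at $p$.
\item[(C2)] $e^{-P}|u|\le\|u\|_j\le e^P|u|$ and $\|d\eps_j(u)\|\le\delta_j\|u\|_j$.
\item[(C3)] The cones $\{|dA_j|\le\omega_j|d\beta|\}$ pairwise meet only at $0$.
\end{itemize}
\end{defi}

From now on $K$ is a large absolute constant, $r=e^{-20P}$ and $\delta=r^K$.

\begin{lemm}\label{chart}
For each $\rho$ there is $C$ with the following property. Suppose that $\rho_1\ge\rho$, $\delta_1\le1/C$, $P\ge C$ and $n_1\ge CP$. Then $\cR_1$ has a renormalization $\cR$ along one track of odd length $L\in[P,CP]$, such that $(A,\beta)$ maps a subset of the ball biholomorphically onto $\cP=D(a_2,1)\times D(\beta(p),r)$. On $\cP$:
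\begin{enumerate}
\item $\|\eps\|\le\delta^2$ and $\|d\eps\|\le\delta(|dA|+|d\beta|)$. The norm $|dA|+|d\beta|$ is within a factor $e^{CP}$ of the Euclidean one.
\item The cone $\{|dA|\le|d\beta|\}$ lies in the cone of $\cR_1$.
\item For $j\ne1$ there is a constant $\lambda_j$, $|\lambda_j|\ge\omega_j$, with $dA_j=\lambda_j\big(d\beta+O(e^{-P})(|dA|+|d\beta|)\big)$. At the center of $\cP$, $\|U_j-U_j(p)\|\le\delta$.
\end{enumerate}
\end{lemm}
\begin{proof}
Follow the critical orbit of $\cR_1$ at $p$ until the width is $\asymp\delta^3$, and close it by Fact \ref{closing}. If $C$ is large then $|B_1|\le\delta^{100}$, so all terms $O(B_1)$ are negligible, with their derivatives. Renormalize along this piece.

Put $r_0=e^{-10P}$. By (C2) and Cauchy's estimates, $(A_1,\beta)$ are coordinates on a bidisc about $p$ of radii $(\omega_1r_0,r_0)$. On it, $\gamma\asymp\delta^3$ is constant up to a factor $1+o(1)$, and $\eps=O(\delta^3)$. We have $W(x,x')=U_1(x,G_1(x'))+O(B_1)$, and $\partial_1W=0$, $\partial_2W=O(\delta^3)$ at the point defining $\mu$. So \eqref{trans} and (C2) give
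\[d\mu=(0.63\ldots+o(1))\,dA_1+O(\delta_1)\,\omega_1d\beta,\qquad\mu(p)=O(\delta^3).\]
Since $A=\mu/(q\gamma^2)$, the pair $(A,\beta)$ is a coordinate system onto $D(0,4)\times D(\beta(p),r_0/2)$. Claims (1) and (2) follow.

On this larger bidisc, $|\partial_AA_j|\le\delta$ and $|\partial_\beta A_j|\le e^{4P}$. By Cauchy's estimates, $\partial_\beta A_j$ varies by $O(e^{-P})$ on $\cP$. Let $\lambda_j$ be its value at the center. Then $|\lambda_j|\ge\omega_j$ by (2) and (C3). Finally, the center is at distance $O(\delta^3e^P)$ from $p$.
\end{proof}

\begin{rema}\label{others}
Consider a real holomorphic curve $\D\to\cP$ tangent to the cone $|dA|\le|d\beta|$, with $d\beta/dt$ within $0.5\%$ of a constant $\ell$. Suppose that it stays within distance $|\ell|/(10\theta)$ of a real point of $\cP$ where all $\cR_j$, $j\neq1$, are quiet. Or suppose that it stays within this distance of the center, and $|\ell|\ge\delta$. By (C2), (C3) and Lemma \ref{chart}, these systems form $(\rho_j,\theta)$-transverse families along the curve, for $\theta\le1/10$.

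When we apply Proposition \ref{wait} to them, we say that they \emph{wait}. This changes only their constants $\rho_j$. It requires their $\delta_j$ to be small. We assume this in Theorems \ref{thmB} and \ref{thmC}, and arrange it in \S\ref{schedule}.
\end{rema}

\begin{theorem}[Renewal]\label{thmB}
Under the hypotheses of Lemma \ref{chart}, there is a configuration of complexity $CP$, with ball inside the old one, in which $\cR_1$ is replaced by $\cR$. This new member is a $\frac12$-quiet $e^{-P}$-system, and $n=Ln_1$. The other members wait once, and any one of them may be the leader.
\end{theorem}
\begin{proof}
By \eqref{trans}, the condition that $g^4(c)$ is the fixed point near $\alpha$ defines a graph $A=a_2+O(\delta^2)$ over $\beta$. Parametrize it by $\beta=\beta(p)+rt/2$, and let the others wait along it. Center the new ball at the point obtained, and take $\omega=1$.
\end{proof}

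\subsection{Splitting}\label{split}

\begin{theorem}[Splitting]\label{thmC}
There is $\rho_*>0$ such that for each $\delta_*>0$ the following holds, under the hypotheses of Lemma \ref{chart} and for $P$ large. The system $\cR$ has a swallow renormalization, which in turn has two renormalizations of period $1$, one at each of its critical points. These \emph{twins} replace $\cR_1$ in a configuration of complexity $O(n)$, with ball inside the old one. They are $\rho_*$-quiet $\delta_*$-systems with $n_j\ge n^2/C$. The other members wait twice, with $\theta$ depending only on $\delta_*$.
\end{theorem}

The proof takes six steps. We work in $\cP$, where $|A-a_2|\le\delta$. There $T\le n\le1/r$, and $|B|$ is smaller than any fixed power of $\delta$. For real parameters $B<0$, because $T$ is odd. Put $\eta=\delta^{0.9}$ and $s_0=r^3$. We choose large absolute constants $t_0$ and $\Theta$, in this order, after $\kappa$ and the radii $r_1$.

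\subsubsection*{Step 1: the first piece}
Pull $0$ back under $Q$ by the branches $+,-,-,\dots,-,+,+,-$, in this order. We obtain a track which starts near $a_2$, stays for a long time near $\alpha$, and ends with $-1.808,\ 1.376,\ 0$. We call it the \emph{run}. Let $\sigma$ be its width for $Q$. Choose its length $L_-\asymp n$ so that
\[t_0\le|B|/\sigma^2\le4t_0\]
at the center of $\cP$. Let $x^-$ be the piece that it defines. Since $L_-\delta=O(\eta)$, the widths of the run and of its truncations for $g$ equal those for $Q$ up to factors $1+O(\eta)$.

Let $y_\pm(x)$ be the two inverse branches of $g$ near $0$. Let $c^*=c+O(B)$ be the critical point of $x\mapsto\Phi(\Phi(x,y_+(x)),x)$. Put
\[v_\pm=\Phi(c,y_\pm(c)),\qquad m=x_1^-(c,c^*),\qquad e=v_+-m.\]
The numbers $v_\pm$ are the critical values of the two strips. By \eqref{Phi}, $v_+-v_-=-2\sqrt{-a_2}\,B\,(1+O(\delta))$. Let $\Delta>0$ be the value of $2\sqrt{-a_2}\,|B|$ at the center, and put
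\[z_1=(v_--m)/\Delta,\qquad z_2=T(\beta-\beta(p)).\]
By \eqref{trans}, $d(v_--m)=(0.63\ldots+o(1))\,dA+O(\delta)\,d\beta$. Also $v_--m=O(\delta^2)$ for $A=a_2$. So $z=(z_1,z_2)$ is a coordinate system onto $D(0,s_0)^2$. There $A=a_2+O(\delta^2)$, and
\begin{equation}\label{z}
|dA|\le O(\delta)|d\beta|+O(B)|dz_1|,\qquad e=\Delta\big(1+z_1+z_2+O(s_0^2)\big).
\end{equation}

\subsubsection*{Step 2: the orbits of the upper strip escape}
Say that an orbit is \emph{in the upper strip at $w$} if $x_0=c+w$, $|w|\le r_1$, and $x_{-1}=y_+(x_0)+O(B)$. Then
\[x_1-x_1^-(x_0,c^*)=w^2(1+O(\delta))+e+O(|Bw|+|B|^2).\]
Below, $w^2$ and $e$ always have small arguments, so this equals $\zeta(1+O(\delta))$ with $\zeta=w^2+e$. If $|\zeta|\le r_1|\sigma|/2$, the orbit follows the run. It comes back to the upper strip at
\begin{equation}\label{turn}
w'=H(\zeta/\sigma)(1+O(\eta)),\qquad\text{where }H(u)=Q^{L_--1}(y_1+\sigma u)=u+O(u^2).
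\end{equation}
We call this a \emph{turn}.

\begin{lemm}\label{escape}
Let $w_*$ be real with $\Delta/(2|\sigma|)\le|w_*|\le r_1/2$, let $e_*=\Delta(1+O(s_0))$ be real, and let $r^5\le s_1\le r^2$. Consider the orbits in the upper strip at $w=w_*\exp(s)$, for parameters as above, with $|s|\le s_1$ and $|e/e_*-1|\le s_1$. At some common time $O(n\log n)$, their position is
\[\xi=\xi_*+\lambda\,(s+O(\kappa)s_1),\]
where $\xi_*$ and $\lambda$ are constants and $1/C\le|\lambda|\le n$.
\end{lemm}
\begin{proof}
Let $w_i$ be the successive turns of the real model $w\mapsto H((w^2+e_*)/\sigma)$ from $w_*$. Then $|w_{i+1}/\sigma|\ge|w_i/\sigma|^2/2$ and $|w_0/\sigma|\ge t_0$. So the turns stop at some $j$ with $2^j\le n$. Moreover $\sum_i(|w_i|+\Delta/w_i^2)=O(r_1+1/t_0)$, which we may take to be $O(\kappa)$.

Write the actual turns as $w_i\exp(\ell_i)$, with $\ell_0=s$. By \eqref{turn},
\[\ell_{i+1}=2\ell_i\big(1+O(|w_{i+1}|+\Delta/w_i^2)\big)+O(s_1\Delta/w_i^2)+O(\eta).\]
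Hence $\ell_j=2^j(s+O(\kappa)s_1)$. This is small, as $ns_1\le r$.

At the last visit, $\zeta_j=w_j^2+e_*>r_1|\sigma|/2$. Choose a truncation of the run, of width $\sigma_k$, with $r_1/8\le|\zeta_j/\sigma_k|\le r_1/2$. The orbit follows it, and ends at $Q^{k-1}(y_1+\zeta)+O(\eta)$. This gives the claim with $\lambda=2^{j+1}\zeta_j/\sigma_k$.
\end{proof}

\subsubsection*{Step 3: the first game}
The orbit with $(x_0,x_1)=(c,v_+)$ follows the run. By \eqref{z} and \eqref{turn}, it arrives in the upper strip at $w_*\exp(s_+)$, where
\[w_*=\Delta/\sigma,\qquad s_+=z_1+z_2+O(s_0^2).\]
Apply Lemma \ref{escape} with $s_1=3s_0$. On the curve $z=(0,s_0t)$, $t\in\D$, the position $\xi$ and its successors form a $\delta$-sequence. Its first term has size between $r^3/C$ and $r^2$ on $[-\frac14,\frac14]$. As $K$ is large, we can take it as the leader and let the other members wait.

We obtain a real parameter $p_1$ on this curve and a time $k_1=O(\log(1/r))$. Let $E$ be the position $k_1$ steps after $\xi$. At $p_1$, the orbit avoids $(-\rho_0,\rho_0)$ from $E$ on.

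\subsubsection*{Step 4: the second piece}
Consider now the orbits which begin with the piece $x^-$, with boundary values $x_0$ and $c+w_*\exp(s)$. We regard $E$ as a function of $(x_0,s,z)$. Lemma \ref{step} shows that $Q^{k_1}$ is univalent on a disc of radius $\asymp\lambda s_0$ about $\xi(p_1)$, with derivative $\asymp1/(\lambda s_0)$. Also $E=Q^{k_1}(\xi)+O(\delta^{1/2})$. So, by Lemma \ref{escape} and Cauchy's estimates,
\begin{equation}\label{E}
dE=\lambda_E\big(ds+O(\kappa)(|ds|+|dz|)\big),\qquad\lambda_E\asymp1/s_0,
\end{equation}
for fixed $x_0$, on a polydisc of radius $\asymp s_0$ about the value of $(s_+,z)$ at $p_1$.

The dependence on $x_0$ is negligible. Indeed $x_0$ acts only through $x^-_{L_--1}$, with derivative $e^{-n^2/C}$ by Lemma \ref{piece}. The next $O(n\log n)$ steps multiply this by at most $e^{O(n\log n)}$.

Follow the orbit of $E$ at $p_1$ until the width is $\asymp\Theta|B|/s_0$, and close it by Fact \ref{closing}. We call the resulting track the \emph{tail}. Its width is much larger than $|B|$. By Lemma \ref{piece}, our orbit follows the tail and ends at $x_L$ exactly when $E=G_1(x_L)+O(B)$, for a certain holomorphic error term. By \eqref{E}, this equation determines $s=s(x_0,x_L,z)$ for $z$ in a bidisc of radius $\asymp s_0$ about $p_1$. Moreover
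\begin{equation}\label{s}
\partial s/\partial z=O(\kappa),\qquad s-s_+=O(\Theta B)\ \text{ at }p_1 .
\end{equation}
This defines a piece $x^+$, of length $L_+=O(n\log n)$ and width $\sigma_+\asymp\Theta B^2$. We choose the tail so that $L_-+L_+$ is odd. The piece inherits $\partial_1x_1=O(B)$ and $\partial_1x_2=O(B^2)$ from $x^-$.

\subsubsection*{Step 5: the swallow}
Renormalize along $x^-$ and $x^+$. The scales are
\begin{equation}\label{scales}
\gamma_-^2\asymp(\Theta/t_0)^{2/3}B^2,\qquad\gamma_+^2\asymp\Theta^{4/3}t_0^{-1/3}|B|^3,
\end{equation}
with constants independent of $\Theta$. Both $\eps'$ and $B'$ are $O(B)$.

By \eqref{ci}, $c_+=c+O(B)$, and then $c_-=c+O(B)$. The piece $x^-$ ends through $+1.376$ and $x^+$ through $-1.376$. So $\varphi_\pm(c)=v_\pm+O(B^2)$, and \eqref{J} gives
\[\mu_\pm=(1+O(\delta))\big(v_\pm-x_1^\pm(c,c_\mp)\big)+O(B^2).\]

We need a sharper estimate of $c_+$. By \eqref{J}, the function $\varphi_+-x_1^+(\cdot,c_-)$ and its derivative are $O(\mu_+)$ at $c_+$. So the derivative of $\Phi(\varphi_+(x),x)$ at $c_+$ is $\partial_1x_2^++O(\mu_+)=O(|B|^2+|\mu_+|)$. Since $\varphi_+(x)=\Phi(x,y_+(x))+O(B^2)$, we get $c_+=c^*+O(|B|^2+|\mu_+|)$. Therefore
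\begin{align*}
\mu_-&=(1+O(\delta))\,\Delta z_1+O(|B|^2+|\sigma\mu_+|),\\
\mu_+&=(1+O(s_0))\,\Delta\,\big(s_+-s(c,c_-,z)\big)+O(B^2).
\end{align*}
By \eqref{s} and Cauchy's estimates, the map $z\mapsto(\mu_-,\mu_+)/\Delta$ has differential $(dz_1,dz_1+dz_2)+O(\kappa)|dz|$. Its value at $p_1$ is $O(\Theta B)$.

It follows that $A'=(A_-',A_+')$ maps a \emph{box}, contained in $|z-z(p_1)|=O(\Theta B)$, biholomorphically onto $D(0,4)^2$. The box is much smaller than $s_0$, so this map is nearly affine. As $\gamma_+^2\ll\gamma_-^2$,
\begin{equation}\label{dbeta}
T\,d\beta=-\frac{\gamma_-^2}{\Delta}\big(dA_-'+O(\kappa)|dA'|\big),\qquad|dz|\le3\,\frac{|\gamma_-|^2}{\Delta}\,|dA'|.
\end{equation}
By \eqref{scales}, \emph{the length of the box in the direction of $\beta$ is at least a fixed fraction of its distance from $p_1$.} This is the purpose of the choice of $\sigma_+$.

\subsubsection*{Step 6: the twins}
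Follow the critical orbit of $Q$ for a long fixed time, and close it with length $L_0\equiv2\bmod4$. Let $\sigma_0$ be the width, and put $\delta_0=|\sigma_0|^{1/2}$. We take $L_0$ so large that $\delta_0\le\delta_*$. This track defines two pieces of the swallow, one starting at each parity. Renormalize along each of them separately. We get two systems of period 1, with parameters $A^{(1)},A^{(2)}$. Their common period $T(L_-+L_+)L_0/2$ under $h_{a\,b}$ is odd.

At $A'=(a_2,a_2)$ both numbers $\mu$ are $O(\sigma_0)$. By \eqref{trans}, their differentials are close to $S_e\,dA_-'+S_o\,dA_+'$ and $S_o\,dA_-'+S_e\,dA_+'$. So $(A^{(1)},A^{(2)})$ are nearly affine coordinates onto $D(0,4)^2$, on a region where $A_\pm'=a_2+O(\sigma_0)$. On $D(0,3)^2$ the functions $\eps^{(i)}$ and their derivatives in these coordinates are $O(\sigma_0)$. Inverting the matrix, \eqref{dbeta} gives a constant $\omega\ge1$ such that
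\[100\,\omega\,d\beta=-1.19\,dA^{(1)}-0.40\,dA^{(2)},\]
up to an error $0.01$ in each coefficient.

Take $\omega$ as the weight of both twins. Their cones then meet only at $0$, and (C2) holds with $\delta_0$ and complexity $O(n)$. In both cones $|dA'|=O(|dA'_-|)$, with a numerical constant. So by \eqref{dbeta} and \eqref{z} they lie in the cone $|dA|\le|d\beta|$ of $\cR$. This gives (C3).

Finally, consider the curve on which the fourth critical iterate of the first twin is its fixed point near $\alpha$. It is a graph $A^{(1)}=a_2+O(\sigma_0)$ over $A^{(2)}$. It contains a real point where the second twin has the same property. Take the disc on it about this point, of radius $\delta_0/4$ in $A^{(2)}$. Along this disc the second twin is $(\frac12,\frac1{10})$-transverse. By Step 5 and Remark \ref{others}, applied with the point $p_1$, the other members are transverse, with $\theta$ depending only on $t_0$, $\Theta$ and $\sigma_0$.

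Apply Proposition \ref{wait} with the second twin as the leader. Center a ball of radius $e^{-Cn}$ at the point obtained. Theorem \ref{thmC} is proved.\qed

\subsection{Construction of the parameter}\label{schedule}
We fix $\delta_*$ so small that a twin can wait once more as the leader and then be renewed. This condition does not involve $N$. So $\theta$ is now an absolute constant.

Let $\rho(N)$ be a lower bound for the quietness of any member after at most $8N$ waits in configurations with at most $N$ members. Let $\delta(N)$ be small enough for all these waits, and for Lemma \ref{chart} with $\rho(N)$. Let $C(N)\ge10^6$ bound the constants $C$ of Lemma \ref{chart} and Theorem \ref{thmB}. We take each new complexity to be at least $10^6$ times the previous one. For $M(N)$ large in terms of these, consider the following condition on a configuration with $N$ members.
\begin{itemize}
\item[$(H_N)$] Each member has waited at most $4N$ times since it was created. Moreover $\delta_j\le\delta(N)$, $P\ge M(N)$ and $n_j\ge M(N)P$.
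\end{itemize}
The H\'enon system at $p=(a_2,0)$ satisfies $(H_1)$ with $\omega_1=1$, provided that $P$ is large and $M(1)P\le\log(1/|b_0|)\le e^P$.

Assume $(H_N)$, and suppose that we wish to split $\cR_1$. A \emph{round} consists of renewing $\cR_1$, and then renewing $\cR_2,\dots,\cR_N$ in turn twice over. It multiplies $P$ by a factor between $10^6$ and $C(N)^{2N}$. It multiplies $n_1$ by a factor between $P$ and $C(N)P$, and each other $n_j$ by at least $P^2$. So $(H_N)$ is preserved. After a round, all $\delta_j\le e^{-P}$, and no member has waited more than $2N$ times. Thus, after enough rounds,
\[P,\qquad 1/\delta_j,\qquad n_j/(Pn_1)\quad(j\ne1)\]
are as large as we please.

Now apply Theorem \ref{thmC}, in which $n\le C(N)Pn_1$. Renew the first twin, with the second as the leader, and then renew the second. The complexity is now $O(n)$, and the two new members have $n_j\ge n^2/C$. So $(H_{N+1})$ holds.

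We continue indefinitely, choosing the member to be split so that every line of descent is split infinitely often. The nested balls shrink to a real parameter $p_\infty$, at which all the systems constructed are defined. The corresponding $(a,b)$ is as close to $(a_2,0)$ as we wish.

\section{Proof of Theorem \ref{thmA}}\label{proofA}

Fix the parameter $p_\infty$, and let $h$ be the corresponding H\'enon map. The systems constructed form a tree with root $h$. There are three kinds of vertices:
\begin{itemize}
\item a member of a configuration, whose child is given by Lemma \ref{chart};
\item a system $\cR$ as in Theorem \ref{thmC}, which we call a \emph{splitting vertex}, and whose child is a swallow;
\item a swallow, whose children are twins.
\end{itemize}
The branches of the tree are indexed by $\{0,1\}^\N$.

\subsection{Proof of Conclusion (1)}\label{cantor}
Consider a vertex of period 1. Each $(X_0,X_1)\in I^2$ determines an orbit segment $x_0,\dots,x_T$ of $h$. The points $(x_{k+1},x_k)$, $0\le k<T$, describe $T$ \emph{cells} diffeomorphic to $I^2$. The map $h$ sends each cell into the next, cyclically. The cells of a descendant lie in those of its ancestors.

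In the interior of a piece, a real orbit stays at a distance from the points $c_i$ which is much larger than the scales $\gamma_i$. For $x^+$ this holds because the turns have $|w|\ge|\sigma|$, and the next $k_1$ steps stay $r^C$ away from $0$. So the times at which a child's coordinates are read can be recognized from the orbit of the parent. By induction the cells of a vertex are pairwise disjoint. Also, the cells of two twins are disjoint, because they come near $0$ at opposite parities.

The coordinates of a parent are Lipschitz functions of those of its child, with constant $O(\max|\gamma_i|)\le1/2$. So the diameters of the cells tend to $0$ along each branch $\omega$. Let $K_\omega$ be the intersection, along this branch, of the unions of cells. Then $h|K_\omega$ is conjugate to an odometer. It lies in the interior of each of these unions, as $\Phi(I^2)$ is interior to $I$. This proves (1).

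\subsection{From a system to its child}
Fix a vertex of the tree. It is a $\delta$-system, where $\delta$ is respectively $\delta_j$, $r^K$ or $O(\sigma_0)$ for the three kinds. Put $\tau=\delta^{1/C_1}$, where $C_1$ is a large absolute constant chosen before $K$. Then $\tau^2$ is much larger than the widths of the pieces. At a splitting vertex, $\tau\le r^6$. Put $\nu=10^{-5}$. Let $d_0$ be small compared to $r_1$; we may assume that $\delta$ is small in terms of $d_0$.

A \emph{pass} of a real orbit in $I$ is a time $k$ with $|x_k|\le d_0$. Its \emph{type} $i$ designates one of the pieces. At a splitting vertex it is the sign of $x_{k-1}$, and in a swallow it is the parity of $k$. We put $d=|x_k-c_i|$ and $X=(x_k-c_i)/\gamma_i$. The pass is an \emph{entrance} if $X\in I$.

\begin{fact}\label{thin}
Condition \eqref{leaf} holds at every pass preceded by three points of the orbit in $I$. It also holds in any connected complex family of orbits containing this one, as long as $|x_k|\le2d_0$ and the earlier terms have modulus less than $3$.
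\end{fact}
\begin{proof}
If the vertex is not splitting, then $|B|\ll\gamma^2$ and there is nothing to prove. At a splitting vertex, compare the orbit with the incoming piece which has the same endpoint $x_k$. The two values of $x_{k-1}$ lie on the same branch, so they differ by $O(B)$. For type $+$, the two values of $x_{k-2}$ also lie on the same branch, by (Q5). Then the values of $x_{k-1}$ differ by $O(B^2)$. So the left side of \eqref{leaf} is $O(B^2)$ for type $-$ and $O(B^3)$ for type $+$. We conclude by \eqref{scales}, as $\Theta$ is large.
\end{proof}

In particular, from an entrance on, the orbit is an orbit in $I$ of a child.

Consider a holomorphic family of orbits $(x_k(t))_k$ with a marked real parameter $t_*$. A \emph{$(D,R)$-disc at time $k$} is a simply connected domain $\Omega\ni t_*$, on which the orbits are defined with modulus less than $3$ up to time $k$, and which $x_k$ maps properly onto $D(x_k(t_*),R)$ with degree at most $D$. It contains discs of every smaller radius.

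We use Rouch\'e's theorem in the following form. Suppose that, on a $(D,R)$-disc at time $k$,
\begin{equation}\label{rouche}
|x_{k'}-G(x_k)|\le|\lambda|R/20,\qquad\text{where }|G'/\lambda-1|\le1/10 .
\end{equation}
Then there is a $(D,0.7|\lambda|R)$-disc at time $k'$, contained in $\{|x_k-x_k(t_*)|<0.95R\}$.

\begin{prop}\label{capture}
Suppose that $x_{k-3},\dots,x_k$ lie in $I$ at $t_*$, and that there is a $(D,\tau)$-disc at time $k$. Then one of the following holds for the orbit of $t_*$.
\begin{itemize}
\item[(a)] It has an entrance from time $k$ on. At the first one there is a $(D,\nu)$-disc for the coordinate $X=X_0$ of the child. On it, $X_{j+1}=Q(X_j)+O(\kappa)$ for $0\le j\le3$.
\item[(b)] It has no entrance, and there are $(D,\nu\tau)$-discs shrinking to $t_*$.
\item[(c)] It has no entrance, and it is eventually an orbit of a child in $[-2.1,2.1]\setminus I$.
\end{itemize}
\end{prop}
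\begin{proof}
We cut the orbit into blocks, and carry a disc across each block by \eqref{rouche}. A block which starts at a pass needs the radius $R=\nu\min(\tau,\max(d,|\gamma_i|))$. Any other block needs the radius $10\nu\tau$. We stop at an entrance.

\emph{Case 0: not a pass.} By (Q3) there is $m$, depending on $d_0$, such that $m$ steps without a pass expand by at least 2. Take $m$ steps, or stop at the next pass if it comes earlier. In the latter case the derivative is at least $1/3$ by (Q1). We take for $G$ the composition of the maps $g$; the error is $O(B)$. The new radius is at least $10\nu\tau$ in the first case, and at least $\nu\tau$ in the second.

\emph{Case 1: $d^2\le d_0|\sigma_i|/4$ and $X\notin I$.} By \eqref{return}, the orbit follows the piece $x^i$ to a pass of type $i+1$. We take $G=Q$ in the rescaled coordinates. As $|X|\ge1.75$, the new radius is $1.4\nu X^2\ge\nu\max(1,|X'|)$ in these coordinates.

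\emph{Case 2: $d^2>d_0|\sigma|/4$.} Here $\sigma$ is the width of the track defining the piece; at a splitting vertex we use the run for both types. We have $g(c)-G_1(c)=O(|B|+|\sigma|^2)\ll d^2$. Take the first truncation of the track with $d^2\ge r_1|\sigma_k|/8$, or the whole track if there is none. Let $G$ be the composition of the maps $g$ along it. The error is $O(B/\sigma_k)$, and $|\lambda|=2d/|\sigma_k|$. If $d\le\tau$, the new radius is at least $\nu d_0/4$. If $d>\tau$, it is at least $\nu\tau r_1/(8d_0)$. Both exceed $10\nu\tau$.

Only passes of type $+$ at a splitting vertex remain.

\emph{Case 3: $r^4|B|\le d^2\le d_0|\sigma|/4$.} By \eqref{turn}, one turn gives a disc about $w'$ of radius at least $r^5|w'|$. Lemma \ref{escape}, with $s_1=2r^5$, then gives a disc of radius at least $r^5/C>10\nu\tau$.

\emph{Case 4: $d_0|\sigma_+|/4<d^2<r^4|B|$.} By \eqref{return}, the orbit follows the run. Its coordinate $s$ differs from that of the piece $x^+(x_0,c_-)$ by $(1+O(\kappa))(x_0-c_+)^2/\Delta$, which is $o(s_0)$. So by \eqref{E},
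\[E-G_1(c_-)=(1+O(\kappa))\,\lambda_E\,(x_0-c_+)^2/\Delta,\]
where $G_1$ refers to the tail. The term $O(B)$ is absorbed, since the right side is at least $|B|/(Cs_0)$. Truncate the tail as in Case 2. The resulting radius is at least $\nu d_0/5>10\nu\tau$.

No block has an entrance in its interior, for the reason given in \S\ref{cantor}. So if there is an entrance we stop at the first, and (a) follows from \eqref{return}.

Otherwise there are infinitely many blocks. Each of them adds an annulus of modulus at least $1/(CD)$ around the next disc, so the discs shrink to $t_*$. If infinitely many blocks are not in Case 1, we have (b). If all but finitely many are in Case 1, then $|X|\le2.1$ at these, for otherwise $|X|$ would grow indefinitely. This is (c).
\end{proof}

Just after an entrance, the past of the orbit is not that of an orbit of the child, so the curve may fold. This is related to the heteroclinic tangencies between renormalization levels found in \cite{LM11}. We only need to bound the degree.

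\begin{fact}\label{four}
There is an absolute $\nu'>0$ with the following property. If $X_{j+1}=Q(X_j)+O(\kappa)$ for $0\le j\le3$ on a $(D,\nu)$-disc for $X_0$, then this disc contains a $(16D,\nu')$-disc for $X_4$.
\end{fact}
\begin{proof}
The polynomial $Q^4-Q^4(X_0(t_*))$ is monic of degree 16. So its modulus is at least some absolute $4\nu'$ on a circle about $X_0(t_*)$ of radius between $\nu/2$ and $0.9\nu$. Take $\kappa\ll\nu'$ and apply Rouch\'e's theorem.
\end{proof}

Given a $(D,R)$-disc $\Omega$, let $\chi:\D\to\Omega$ be a real Riemann map with $\chi(0)=t_*$. Then $f=(x_k\circ\chi-x_k(t_*))/R$ is a Blaschke product of degree at most $D$, and $f(0)=0$. Put $J_0=[-\frac12,\frac12]$. On $J_0$, $\chi$ has bounded distortion.

\begin{fact}\label{blaschke}
We have $\max_{J_0}|f|\ge6^{-D}$. For $0<\epsilon<1$, the set $\{u\in J_0:|f'(u)|<\epsilon\}$ has length at most $30\,\epsilon^{1/(2D)}$.
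\end{fact}
\begin{proof}
The factors $1-\bar a_iu$ in the denominator of $f$ have modulus in $[\frac12,\frac32]$ on $J_0$. A monic polynomial of degree at most $D$ has maximum at least $4^{-D}$ on $J_0$. This gives the first claim, and hence $\max_{J_0}|f'|\ge6^{-D}$.

So the numerator of $f'$, a polynomial of degree at most $2D$, has maximum at least $24^{-D}$ on $J_0$. It is at most $(9/4)^D\epsilon$ on the set in question. By the Remez inequality \cite{BE95}, a real polynomial of degree at most $m$ is smaller than $\epsilon'$ times its maximum on a subset of $J_0$ of length at most $4\epsilon'^{1/m}$.
\end{proof}

\subsection{Proof of Conclusion (2)}
A bounded forward orbit of $h$ satisfies $\limsup|x_k|\le2$. So by Fact \ref{beta}, almost every such orbit enters $I^2$. The cells are smooth images of $I^2$, and $h$ is a diffeomorphism. It therefore suffices to show that, at each vertex, almost every orbit in $I$ has an entrance.

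Fix $x_{-1}\in I$ and consider the family $x_0=t$. By Fact \ref{four}, Proposition \ref{capture} applies at each $t_*\in I$, with $D=16$. Alternative (c) concerns a set of zero area, by Fact \ref{beta}.

Suppose that (b) holds, and take one of the shrinking discs. By Fact \ref{blaschke}, $x_k\circ\chi(J_0)$ is an interval of length at least $6^{-16}\nu\tau$. By (Q2), its image under $Q^m$ contains the core for some $m=O(\log(1/\tau))$. As $C_1$ is large, $4^m\delta$ is small. So $x_{k+m}\circ\chi(J_0)$ contains $[-1,1]$. The type is constant on an arc which crosses $[-d_0,d_0]$, so some point of $J_0$ has a pass with $X=0$.

The function $x_{k+m}\circ\chi$ has Lipschitz constant at most $5^m C$ on $J_0$. Hence a proportion of $\chi(J_0)$ which depends only on the vertex consists of points with an entrance. So $t_*$ is not a density point of the set of points without entrance. By Lebesgue's density theorem and Fubini's theorem, that set is null.

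Thus almost every bounded orbit enters the cells of all vertices of some branch $\omega$. It is attracted by $K_\omega$, which is uniquely ergodic. This proves (2).

\subsection{Proof of Conclusion (3)}
Suppose that $K_\omega$ attracts a set of positive area. Then there is a line $t\mapsto(t,y_0)$, $y_0\in I$, on which the set $Z\subset I$ of attracted points has positive length. Consider a splitting vertex of the branch $\omega$, at depth $m$ in the tree, with its number $\tau=\tau_m$. Call $t$ \emph{$m$-good} if its orbit satisfies the hypothesis of Proposition \ref{capture} at this vertex with $D=1$. This is an open condition.

\begin{lemm}
The length of the set of points of $Z$ which are not $m$-good tends to $0$ as $m\to\infty$.
\end{lemm}
\begin{proof}
Let $t_*\in Z$. Its orbit has entrances at all vertices of the branch. Apply Fact \ref{four} and Proposition \ref{capture}(a) alternately. We obtain a $(D,\nu')$-disc at our vertex, four steps after the entrance into it, with $D=16^{m+1}$. Let $\chi$ and $f$ be as above, and define $\epsilon$ by $\nu'\epsilon^2=400\,\tau_m$.

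If $u\in J_0$ and $|f'(u)|\ge\epsilon$, then $f$ is univalent on $D(u,\epsilon/100)$, and the image contains $D(f(u),\epsilon^2/400)$. So $\chi(u)$ is $m$-good. By Fact \ref{blaschke}, the proportion of points of $\chi(J_0)$ which are not $m$-good is $O(\epsilon^{1/(2D)})$.

The intervals $\chi(J_0)$ lie in a bounded set, and their interiors cover $Z$. Each compact subset of $Z$ has a subcover of multiplicity at most 2. So the length to be estimated is $O(\epsilon^{1/(2D)})$.

Each application of Theorem \ref{thmB} or \ref{thmC} multiplies the complexity by at least $10^6$, and increases the depth by at most 3. Hence $\log(1/\tau_m)\ge100^m$, and $\epsilon^{1/(2D)}\to0$.
\end{proof}

So some density point $t_*$ of $Z$ is $m$-good for infinitely many $m$. For these $m$, Proposition \ref{capture}(a) gives a domain $\Omega_m\ni t_*$ which the coordinate $X_0$ of the swallow maps \emph{univalently} onto a disc of radius $\nu$.

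These domains shrink to $t_*$. Indeed, consider the first pass with $d^2\le d_0|\sigma_i|/4$ at which a block starts, or the entrance itself. There the radius of the disc is reduced from $\nu\tau_m$ to at most $\nu|\sigma|^{1/2}$, and $|\sigma|^{1/2}/\tau_m\to0$.

On the real half-size disc, $X_0$ describes an interval of length $\nu$. By (Q2) there is an absolute $k$ such that both $X_k$ and $X_{k+1}$ cover $[-1,1]$ there, since $\kappa$ and $\sigma_0$ are small. One of these two times has the parity of the twin which is \emph{not} on the branch $\omega$. That twin has the fixed scale $\gamma\asymp\sigma_0$. So a subinterval of definite length has an entrance into it, and is disjoint from $Z$.

By Koebe's theorem, a definite proportion of arbitrarily small intervals about $t_*$ lies outside $Z$. This contradicts the choice of $t_*$, and proves (3).

Finally, an orbit of $h$ which is unbounded tends to infinity, so the basin of a probability measure consists of bounded orbits. By (2), a physical measure would be the invariant measure of some $K_\omega$, and almost every point of its basin would be attracted by that $K_\omega$. This is excluded by (3). Theorem \ref{thmA} is proved.\qed

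\end{document}
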